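# Polynomial Mixing for the Two-Dimensional Potts Model at Every Temperature Below the Critical One

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Glauber dynamics of the ferromagnetic $q$-state Potts model in a square of side $L$ whose boundary spins all have the same color. We prove that, for every $q\ge2$ and every temperature below the critical one, the relaxation time and the mixing time are at most a power of $L$. This was known for the Ising model, $q=2$, through arguments based on monotonicity. For $q\geq3$ the dynamics is not monotone and the interfaces form networks with junctions. We show that the free energy of any such network can be lowered by a large multiple of $\log L$ by crossing a barrier of order $\log L$.

## 1. Introduction

In the phase coexistence region, a spin system relaxes through the motion of the interfaces between its pure phases. When the boundary condition selects one phase, Lifshitz [14] predicted that the domains of the other phases shrink under surface tension and leave a box of side $L$ in a time of order $L^2$. Even a polynomial bound is hard to prove, because the force on a large smooth interface is very weak and one has to exclude that microscopic effects pin it.

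For the Ising model in a square with plus boundary conditions, the upper bound on the mixing time was lowered to $\exp(L^{1/2+o(1)})$ in [16] and to $\exp(L^{o(1)})$ in [17], both at low enough temperature. The bound $L^{O(\log L)}$ was obtained in [15] at all subcritical temperatures. Very recently Ganguly and Gheissari [8] proved a polynomial bound in the same range. All these proofs use the monotonicity of the Ising dynamics, which reduces the problem to two extremal initial states and to a single interface.

Much less is known without monotonicity. Posta [18] studied one solid-on-solid interface with exponentially decaying interactions of arbitrary sign, and showed that it crosses a box in a time of order at most $L^3$. The basic non-monotone lattice model is the Potts model with $q\ge3$ colors, where a new difficulty appears. The initial state may be a foam of grains of different colors, separated by straight walls that meet at balanced triple junctions, so that most of the network feels no force at all. Cluster dynamics can be handled through the monotone random-cluster model [4], [19]. As observed in [9], this route is not available for the single-spin dynamics. For $q\geq3$ below the critical temperature we know of no published bound better than $e^{O(L)}$.

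In this paper we prove a polynomial bound for every $q\ge2$, in the whole range $\beta>\beta_c(q)$ (Theorem 2.1). For $q=2$ this gives a different proof of the main theorem of [8].

The proof has no recursion over scales and no coupling of trajectories. We show that every configuration containing a long wall admits a move which multiplies its weight by a large power of $L$ and costs only a power of $L$. There are two cases.

- In some box of side $O(\log L)$, the walls are far from a network of minimal length. Then we resample that box.
- Otherwise, a maximum principle produces a junction-free piece of wall, possibly very long, whose slope changes by a fixed amount. We translate this piece rigidly by a distance of order $\log L$, one column at a time.

In the second case translation invariance makes the long middle part neutral, and strict convexity of the surface tension gives a gain at the two ends.

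Several tools are borrowed. The description of Potts interfaces by flower domains and minimal networks is due to Coquille, Duminil-Copin, Ioffe and Velenik [6], and uses the skeleton method of [5]; Section 5 proves the variant we need. Counting paths through complementary configurations goes back to [13], and was used for the Ising model in [16]. The comparison in Section 4 is close to those of Ullrich [19]. Combining a Poincaré inequality on a good set with an escape estimate on its complement is the usual Lyapunov scheme [2].

## 2. Notation and Results

Fix an integer $q\ge2$ and $\beta>\beta_c(q)=\log(1+\sqrt q)$. Points of $\mathbb Z^2$ are called *sites*, and $\Lambda=\{1,\dots,L\}^2$. A configuration is an element $\sigma\in\{1,\dots,q\}^\Lambda$, extended by $\sigma_x=1$ for $x\notin\Lambda$. Let $E$ be the set of nearest neighbor pairs with at least one site in $\Lambda$. The *Gibbs measure* is
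$$\mu(\sigma)\propto\exp\Big(-\beta\sum_{\{x,y\}\in E}\mathbf 1(\sigma_x\neq\sigma_y)\Big).$$
Let $\mu_x$ be the conditional expectation given the colors of all sites other than $x$. The *Glauber dynamics* has generator and Dirichlet form
$$G_Lf=\sum_{x\in\Lambda}(\mu_xf-f),\qquad \mathcal E(f)=\sum_{x\in\Lambda}\mu\big[(f-\mu_xf)^2\big].$$
Its *spectral gap* $\lambda_1(G_L)$ is the infimum of $\mathcal E(f)/\mathrm{Var}_\mu(f)$ over non-constant $f$. Our result is the following.

**Theorem 2.1.** *For every $q\ge2$ and $\beta>\beta_c(q)$ there exists $K=K(\beta,q)$ such that, for all $L\ge2$ and $t\ge0$,*
$$\lambda_1(G_L)\ge L^{-K},\qquad \max_\sigma\big\|e^{tG_L}(\sigma,\cdot)-\mu\big\|_{TV}\le\exp\big(KL^2-tL^{-K}\big).\tag{2.1}$$

Thus, whatever arrangement of grains the system starts from, it is in equilibrium after a polynomial time. By comparison of Dirichlet forms, the same holds for any reversible single-site rates bounded away from $0$ and $\infty$. The exponent we obtain depends on $\beta$ and $q$; we do not prove the value $2$ predicted for the mixing time.

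**Remark 2.2.** The letter $K$ denotes constants in statements, and $C,c$ denote positive constants in proofs. They may change from line to line, and depend only on $\beta$ and $q$ unless we say otherwise. Distances are Euclidean unless specified, and $B(x,t)$ is the closed disc of center $x$ and radius $t$.

## 3. Proof of Main Result

In this section we reduce Theorem 2.1 to two inequalities. The first says that slow relaxation can only come from configurations with a long wall. The second says that the dynamics leaves such configurations quickly.

Walls are defined through the Edwards–Sokal coupling (see [11]). Put $p=1-e^{-\beta}$. Given $\sigma$, each pair in $E$ whose two colors agree is declared a *bond* with probability $p$, independently. We write $\mathbf P$, $\mathbf E$ for the joint law and expectation. A *grain* is a connected component of the graph of bonds which is contained in $\Lambda$. Given the bonds, the grains have independent uniform colors, and all other sites have color $1$.

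Let $\Lambda^*$ be the square of the dual lattice with vertex set $\{\frac12,\dots,L+\frac12\}^2$. An edge of $\Lambda^*$ is *open* if it does not cross a bond, and $\eta$ denotes the resulting configuration. From now on the words vertex, edge, path and cluster refer to the dual lattice.

For a finite graph $H$, let $\psi_H$ be the free random-cluster measure, with weights
$$\big(q(1-p)/p\big)^{\#\text{open edges}}\,q^{\#\text{clusters}}.$$
The law of $\eta$ is $\psi_L:=\psi_{\Lambda^*}$. Since $\beta>\beta_c$, these parameters are subcritical [3]. Let $\psi$ be the infinite volume measure. We use the following known facts.

**(P1)** ([11], Chapters 3 and 4.) The measures $\psi_H$ and $\psi$ satisfy the FKG inequality. For subgraphs $H\subset H'$ of the lattice, $\psi_H\preceq\psi_{H'}\preceq\psi$. The measure $\psi_H$ is $\psi$ conditioned on all other edges touching $H$ being closed. Conditioning on the states of some edges gives the random-cluster measure on the other edges, with vertices identified according to the open connections. Making $k$ identifications of vertices changes probabilities by a factor at most $q^k$. Changing $k$ edges changes the weight of a configuration by a factor at most $e^{Kk}$ (*finite energy*).

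**(P2)** ([3], [7], [12].) Under $\psi$, the cluster of a given vertex has at least $n$ vertices with probability at most $Ke^{-n/K}$.

**(P3)** (Ratio mixing: [1], together with [3], [7]; see also [6], Section 2.) Let $A$ and $A'$ depend on two sets of at most $N$ edges each, at distance at least $K\log(N+1)$. Then
$$\tfrac12\psi(A)\psi(A')\le\psi(A\cap A')\le2\psi(A)\psi(A').$$

**(P4)** ([5], together with [3], [7].) There is a norm $\tau$ on $\mathbb R^2$, the *surface tension*, such that
$$e^{-\tau(y-x)-o(|y-x|)}\le\psi(x\leftrightarrow y)\le e^{-\tau(y-x)}.$$
It is invariant under the symmetries of the square and is $C^1$ away from $0$, and its unit ball is strictly convex.

**(P5)** ([4], Theorem 1.1.) The single-edge heat-bath chain for $\psi_L$ mixes in $O(L^2\log L)$ steps. In particular, if $\eta^e$ is $\eta$ with the edge $e$ changed, then for every function $F$
$$\mathrm{Var}_{\psi_L}(F)\le L^K\sum_e\psi_L\big[(F(\eta^e)-F(\eta))^2\big].$$

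For $w\ge1$, let $\Gamma=\Gamma_w(\eta)$ be the set of vertices whose open cluster has diameter at least $w$. These are the *long walls*.

**Proposition 3.1.** *There exists $K_1$ such that, for all $L\ge2$, $w\ge1$ and $f=f(\sigma)$,*
$$\mathrm{Var}_\mu(f)\le L^{K_1}\Big(e^{K_1w}\mathcal E(f)+\mathbf E\big[f^2;\Gamma_w\ne\emptyset\big]\Big).$$

This is proved in Section 4. The core of the paper is the next estimate, proved in Sections 5–7.

**Proposition 3.2.** *For every $\alpha>0$ there exists $K_2=K_2(\alpha,\beta,q)$ with the following property. For all large $L$ there is $w\in[1,K_2\log L]$ such that, for all $f=f(\sigma)$,*
$$\mathbf E\big[f^2;\Gamma_w\neq\emptyset\big]\le L^{K_2}\mathcal E(f)+L^{-\alpha}\mu(f^2).$$

*Proof of Theorem 2.1.* Let $\mu(f)=0$ and take $\alpha=K_1+1$. For large $L$ the two propositions give
$$\mu(f^2)\le L^{K_1}\big(L^{K_1K_2}+L^{K_2}\big)\mathcal E(f)+L^{-1}\mu(f^2).$$
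This proves the first bound in (2.1); the finitely many remaining values of $L$ are covered by increasing $K$. The second bound follows, because the total variation distance is at most $(\min_\sigma\mu(\sigma))^{-1/2}e^{-t\lambda_1(G_L)}$ and $\min_\sigma\mu(\sigma)\ge e^{-CL^2}$. $\square$

## 4. Recoloring Thin Grains

Here we determine which changes of $\eta$ are controlled by the Dirichlet form of the spin dynamics. The point is that a thin grain can be recolored cheaply, however long it is.

A set of sites is *$k$-thin* if its intersection with every column has diameter at most $k$. Let $\sigma^{Y,i}$ be $\sigma$ with the set $Y$ given color $i$. For a fixed function $f=f(\sigma)$ define
$$h(\eta)=\mathbf E[f^2\mid\eta]^{1/2},\qquad W_k(\eta)=\sum_Y\sum_{i=1}^q\mathbf E\big[(f(\sigma)-f(\sigma^{Y,i}))^2\mid\eta\big],$$
where $Y$ runs over the $k$-thin grains.

**Lemma 4.1.** *For all $k\ge1$ we have $\psi_L(W_k)\le L^2e^{Kk}\mathcal E(f)$.*

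*Proof.* Order the sites column by column, and recolor $Y$ one site at a time in this order. For $x\in Y$, let $\xi$ be the configuration just before $x$ is recolored. By the Cauchy–Schwarz inequality,
$$(f(\sigma)-f(\sigma^{Y,i}))^2\le L^2\sum_{x\in Y}(f(\xi)-f(\xi^{x,i}))^2 .$$
Remove the bonds between the recolored part of $Y$ and the rest of $Y$. The remaining bonds are compatible with $\xi$. Each removed bond has an endpoint in the column of $x$, within distance $k$ of $x$. So the removed bonds lie in a set of at most $Ck$ pairs determined by $x$, and the $\mathbf P$-weight changes by a factor at most $e^{Ck}$.

Given $x$, $i$, the new joint configuration and the set of removed bonds, we recover the old bonds, then $Y$, then $\sigma$. Hence
$$\psi_L(W_k)\le L^2e^{Ck}\sum_{x,i}\mu\big[(f(\sigma)-f(\sigma^{x,i}))^2\big].$$
The last sum is at most $C\mathcal E(f)$. $\square$

**Lemma 4.2.** *Let $\eta^-\le\eta^+$ differ only at the edge $e$.*

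*i) We have $h(\eta^-)^2\le q\,h(\eta^+)^2$ and $\big(\mathbf E[f|\eta^-]-\mathbf E[f|\eta^+]\big)^2\le q\,\mathrm{Var}(f|\eta^+)$.*

*ii) Suppose that the endpoints of $e$ are not connected in $\eta^-$, or that $e$ lies on an open circuit of $\eta^+$ enclosing a $k$-thin set of sites. Then $|h(\eta^+)-h(\eta^-)|^2\le W_k(\eta^+)$.*

*Proof.* Let $x,y$ be the two sites separated by $e$. The law of $\sigma$ given $\eta^-$ is its law given $\eta^+$, conditioned on $\sigma_x=\sigma_y$. This event has probability $1$ or $1/q$, which gives i).

In the first case of ii), planar duality shows that $\sigma_x=\sigma_y$ already holds given $\eta^+$, so the two laws coincide. In the second case one of the two sites, say $x$, lies in a $k$-thin grain $Y$ of $\eta^+$ which does not contain $y$. The map $\sigma\mapsto\sigma^{Y,\sigma_y}$ sends the law given $\eta^+$ to the law given $\eta^-$. The claim follows from the triangle inequality in $L^2$. $\square$

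*Proof of Proposition 3.1.* Put $V(\eta)=\mathrm{Var}(f|\eta)$. By (P5), Lemma 4.2 i) and finite energy, the variance of $\mathbf E[f|\eta]$ is at most $L^C\psi_L(V)$. Therefore $\mathrm{Var}_\mu(f)\le L^C\psi_L(V)$.

Every grain is enclosed by an open circuit. So if $\Gamma_w=\emptyset$, all grains are $w$-thin, and $V\le W_w$ by the Efron–Stein inequality. If $\Gamma_w\neq\emptyset$ we use $V\le h^2$. Lemma 4.1 completes the proof. $\square$

## 5. The Walls in a Small Box

In this section we show that, whatever the configuration outside a box, the walls inside it are very likely to be close to a network of minimal length. The argument follows [6]. We count the length of each cluster separately, because we shall have to exclude two walls running side by side.

A *network* $F$ is a finite family of segments, possibly reduced to points, and $|F|$ is the sum of their $\tau$-lengths. Let $\pi$ be a partition of a finite set $X$ of points. We say that $F$ *realizes* $\pi$ if each block of $\pi$ lies in one connected component of $F\cup X$. Let $\mathfrak m(\pi)$ be the infimum of $|F|$ over such networks.

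A network realizing $\pi$ contains a forest with leaves in $X$ which realizes $\pi$. Straightening the arcs of this forest leaves at most $2|X|$ segments. Hence the infimum is attained with at most $2|X|$ segments, and it is continuous in the positions of the points. If $X$ lies in a rectangle parallel to the axes, a minimizer can be found inside it. Indeed $\tau$ is convex and even in each coordinate, so projecting on the rectangle does not increase lengths.

Fix $x\in\Lambda^*$ and $n\le L/4$. Let $Q_n=Q_n(x)$ be the rectangle induced by the vertices of $\Lambda^*$ at $\ell^\infty$-distance at most $n$ from $x$. Let $S_n$ be the set of those at distance exactly $n$. For $m<n$ define:

- $H_m$, the set of vertices joined to $S_n$ by an open path of $Q_n$ using no edge of $Q_m$;
- $X_m=H_m\cap Q_m$, which is a subset of $S_m$;
- $\mathcal D_m$, the graph with vertex set $X_m\cup(Q_n\setminus H_m)$, whose edges are those of $Q_m$ and those of $Q_n$ with no endpoint in $H_m$.

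The open clusters $Z_1,Z_2,\dots$ of $\mathcal D_m$ which meet $X_m$ are called *marked*. They induce a partition $\pi$ of $X_m$. An unmarked cluster of $\mathcal D_m$ is a whole cluster of $\eta$.

**Definition 5.1.** Let $M$ be the constant of Proposition 5.2 below, and let $\theta>0$. We say that $\eta$ is *$\theta$-tight at $(x,n)$* if, for some $m\in[n/2,n)$, we have $|X_m|\le M$ and:

a) there are connected networks $F_i\supset Z_i\cap X_m$, with $F_i$ at Hausdorff distance at most $\theta n$ from $Z_i$, such that $\sum_i|F_i|\le\mathfrak m(\pi)+\theta n$;

b) every unmarked cluster of $\mathcal D_m$ has diameter less than $\theta n$.

**Proposition 5.2.** *There exists $M$ such that for every $\theta>0$ there is $K=K(\theta,\beta,q)$ with the following property. If $K\le n\le L/4$ and $x\in\Lambda^*$, then for all $f$*
$$\mathbf E\big[f^2;\ \eta\text{ is not $\theta$-tight at }(x,n)\big]\le e^{Kn}\mathcal E(f)+2e^{-n/K}\mu(f^2).$$

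*Proof.* Let $\Delta$ be the set of sites at the centers of the faces of $Q_n$. Let $\mathcal G$ be generated by the colors outside $\Delta$ and the edges outside $Q_n$. We shall prove that
$$\mathbf P(\text{not tight}\mid\mathcal G)\le e^{-n/K}.\tag{5.1}$$
This is enough. Indeed
$$f^2\le2\big(f-\mathbf E[f|\mathcal G]\big)^2+2\,\mathbf E[f|\mathcal G]^2 .$$
The first term is bounded by Lemma A.2, and the second by (5.1).

Given $\mathcal G$, the law of $\eta$ on $Q_n$ is $\psi_{Q_n}(\cdot\,|\,\mathcal C)$. Here $\mathcal C$ is the event that no path of bonds through $\Delta$ joins two boundary sites of different colors. The boundary color can change only at vertices of $S_n$. So, by planar duality, $\mathcal C$ is increasing and depends only on which vertices of $S_n$ are connected to each other. It holds when the whole boundary of $Q_n$ is open, hence $\psi_{Q_n}(\mathcal C)\ge e^{-Cn}$.

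**Step 1. There are few marked points.** Under $\psi_{Q_n}$, reveal one after the other the clusters of the at most $8n$ vertices of $S_n$. By (P1), the size of each new cluster is conditionally dominated by the size of a cluster under $\psi$. By (P2) and the exponential Markov inequality, we can choose $M$ so that their total size exceeds $Mn/4$ with probability at most $e^{-n}\psi_{Q_n}(\mathcal C)$. The sets $X_m$ are disjoint subsets of these clusters. So, with conditional probability at least $1-e^{-n}$, some $m\in[n/2,n)$ has $|X_m|\le M$.

Now fix $m$, and condition on $H_m$ and on the states of the edges of $Q_n$ not in $\mathcal D_m$. Assume that $|X_m|\le M$. The conditional law on $\mathcal D=\mathcal D_m$ is within a factor $q^M$ of $\psi_{\mathcal D}$. The event $\mathcal C$ now says that $\pi$ belongs to a certain family of partitions, which is closed under coarsening. There are fewer than $n$ values of $m$ and boundedly many partitions. So it suffices to show, for each partition $\pi_0$ of this family, that
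$$\psi_{\mathcal D}\big(\pi=\pi_0,\ \text{a) or b) fails}\big)\le e^{-cn}\,\psi_{\mathcal D}(\mathcal C)\tag{5.2}$$
for large $n$, with $c>0$ depending on $\theta$.

**Step 2. A lower bound.** Take a minimal network for $\pi_0$ inside $Q_m$, with at most $2M$ segments, and round its nodes to vertices. By (P1) and Lemma A.1,
$$\psi_{\mathcal D}(\mathcal C)\ge e^{-\mathfrak m(\pi_0)-o(n)}.\tag{5.3}$$

**Step 3. Skeletons.** Put $d=\sqrt n$ and $d'=d+\log^2n$. Let $Z$ be a marked cluster and let $y_0$ be the first point of its block. Suppose that $y_0,\dots,y_{j-1}\in Z$ have been chosen, and let $U_j$ be the set of vertices within $\tau$-distance $d'$ of one of them.

If all of $Z$ is within $\tau$-distance $3d$ of these points, stop. Otherwise, follow an open path of $Z$ from a vertex at $\tau$-distance more than $3d$ from them to $y_0$. Let $y_j$ be its last vertex before it first enters $U_j$. Then $y_j$ is within $\tau$-distance $d'+C$ of an earlier point. Moreover the following event $A_j$ occurs: an open path, avoiding $U_j$ and contained in $\{\tau(\cdot-y_j)\le d+C\}$, joins $y_j$ to a vertex at $\tau$-distance at least $d$.

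For a given sequence $y_0,\dots,y_N$, the events $A_j$ depend on sets at mutual distance at least $c\log^2n$. Each has $\psi$-probability at most $Cne^{-d}$, by (P4). We use (P3) and sum over the positions of the points in $Q_n$. The increasing event that such a sequence $y_1,\dots,y_N$ exists then has $\psi$-probability at most $(n^Ce^{-d})^N$.

Let $N_i$ be the number of steps performed in $Z_i$. Revealing the marked clusters one at a time and using (P1), we get for all integers $n_i\ge0$
$$\psi_{\mathcal D}\big(\pi=\pi_0,\ N_i\ge n_i\text{ for all }i\big)\le(n^Ce^{-d})^{\sum_in_i}.\tag{5.4}$$

Build $F_i$ by joining each $y_j$ to the nearest earlier point, and each point of $Z_i\cap X_m$ to the nearest $y_j$. Then $F_i$ is within Hausdorff distance $Cd\le\theta n$ of $Z_i$, and
$$\sum_i|F_i|\le(d'+C)\sum_iN_i+3Md .$$
So, if a) fails, $\sum_iN_i$ is at least a deterministic integer $N=O(\sqrt n)$ which satisfies $Nd\ge\mathfrak m(\pi_0)+\theta n-o(n)$. Summing (5.4) over the at most $(N+1)^M$ ways of writing $N=\sum_i n_i$ gives
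$$\psi_{\mathcal D}\big(\pi=\pi_0,\ \text{a) fails}\big)\le e^{-\mathfrak m(\pi_0)-\theta n+o(n)} .$$
Together with (5.3), this is (5.2) for a).

Finally, the marked clusters decide whether $\mathcal C$ holds. Given them, the rest of the configuration is dominated by $\psi$. So b) fails with conditional probability at most $Cn^2e^{-c\theta n}$, by (P2). $\square$

## 6. Finding a Bent Wall

This section is deterministic. We show that, if $\eta$ is tight everywhere and $\Gamma\neq\emptyset$, then $\Gamma$ contains an isolated piece of wall along which the slope changes by a fixed amount. The idea is to walk upwards along $\Gamma$. Every junction has a branch that keeps climbing, so the walk can stop climbing only by bending between two junctions.

We use three lengths, $r$, $\rho=\delta r$ and $w=\varepsilon\rho$, and we put $\Gamma=\Gamma_w$. A point $x\in\Gamma$ is *flat along a line* $l\ni x$ if

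- every point of $\Gamma\cap B(x,\rho)$ is within distance $w$ of $l$, and
- every point of $l\cap B(x,\rho)$ is within distance $w$ of $\Gamma$.

**Lemma 6.1.** *There exist $\kappa,\delta\in(0,1/100)$ such that, for every $\varepsilon\in(0,1)$, the following holds for all small enough $\theta$. Let $x\in\Gamma$, let $\eta$ be $\theta$-tight at $(x,r)$, and let $\mathbf e=(0,1)$. Then the cluster of $x$ has diameter at least $r/2$. Moreover, either $x$ is flat, or there is a point $y\in\Gamma$, flat along a line with unit direction $u$, such that*
$$u\cdot\mathbf e\ge\kappa,\qquad (y-x)\cdot\mathbf e\ge\rho.$$

*Proof.* Assume $\theta r\le w$. Inside $Q_{r/3}(x)$, the set $\Gamma$ coincides with the union of the marked clusters. Indeed, unmarked clusters have diameter less than $w$, while a marked cluster that meets $Q_{r/3}(x)$ has diameter at least $r/6$. In particular the cluster of $x$ reaches $S_m$, which is the first claim.

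Suppose that the second claim fails along a sequence with $\theta\to0$. Move $x$ to the origin and divide lengths by $r$. Along a subsequence, the marked points converge to a family $X$, at distance at least $1/2$ from $0$, and the partition $\pi$ is fixed.

From each $F_i$ extract a tree spanning its block, and straighten its arcs. The result still realizes $\pi$, so by a) these operations remove a total length at most $\theta$. By strict convexity of $\tau$, they move $F_i$ by $o(1)$ in Hausdorff distance. Hence, along a further subsequence, the union of the marked clusters converges to $F\cup X$. Here $F$ is a minimal network for $\pi$ with at most $2M$ segments, and $0\in F$.

By minimality the segments of $F$ do not overlap. So $F$ is a plane graph with straight *sides* and at most $N_0=N_0(M)$ *nodes*. The nodes are the points of $X$ and points of degree at least $3$, since any other point of degree $1$, or corner of degree $2$, could be removed. We need three properties of $F$.

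*(i) Two sides leaving a node form an angle at least $\phi_0=\phi_0(\tau)>0$.* Otherwise, delete a short initial piece of one side and reconnect its free end to the other side. This shortens $F$.

*(ii) If $\kappa$ is small, every node outside $X$ has an outgoing unit direction $u$ with $u\cdot\mathbf e\ge2\kappa$.* Let $u^1,\dots,u^k$ be the outgoing directions, so that $3\le k\le2\pi/\phi_0$. Moving the node vertically shows that $\sum_i\partial_2\tau(u^i)=0$. By symmetry and strict convexity, the continuous function $\partial_2\tau(u)$ has the sign of $u_2$ and vanishes only when $u_2=0$. Suppose that $u^i_2<2\kappa$ for all $i$. Then all terms of the sum are small in absolute value, uniformly as $\kappa\to0$, so all the $u^i$ are nearly horizontal. Two of them then form an angle less than $\phi_0$, contradicting (i).

*(iii) There is $C_1=C_1(\tau)$ such that, if $y\in F$ is at distance at least $C_1t$ from all nodes, then $F\cap B(y,t)$ is a diameter of this disc.* Otherwise a second side passes within distance $t$ of $y$. Both sides extend for a length $(C_1-1)t$ in each direction without meeting. So they contain two segments of this length whose corresponding endpoints are within distance $3t$. Replace one of these segments by two connections to the other. This shortens $F$ if $C_1$ is large.

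If $0$ is at distance at least $2C_1\delta$ from all nodes, then $F\cap B(0,2\delta)$ is a diameter. In this case $x$ is flat far enough along the sequence, a contradiction.

Otherwise, start from a node within distance $2C_1\delta$ of $0$, and follow sides given by (ii) for a total length $1/5$. For small $\delta$ this path stays in $B(0,1/4)$, and it visits no node twice. The part of it within distance $2C_1\delta$ of a node has length at most $4C_1N_0^2\delta<1/10$. So its second half contains a point $y$ to which (iii) applies with $t=2\delta$. For small $\delta$ we also have
$$y\cdot\mathbf e\ge\kappa/5-2C_1\delta\ge2\delta .$$
Far enough along the sequence, a point of $\Gamma$ close to $y$ has all the required properties. This is again a contradiction. $\square$

From now on $\kappa$ and $\delta$ are fixed, and we set
$$r=\lceil A\log L\rceil,\quad \rho=\delta r,\quad \ell=\lfloor\kappa\rho/100\rfloor,\quad s=2\lfloor\varepsilon_1\ell\rfloor,\quad w=\varepsilon\rho.\tag{6.1}$$
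The parameters are chosen in this order: $\varepsilon_1$ small, $\varepsilon$ small, $\theta$ small, $A$ large, and finally $L$ large. Thus $w\ll s\ll\ell\ll\rho\ll r$. The constants $C,c$ do not depend on these choices.

For a vertex $z$, let $\Phi(z)$ be the lowest vertex of the column $z_1+s/2$ which is joined to $z$ by an open path in $Q_s(z)$, if there is one.

**Definition 6.2.** For $z^0\in\Lambda^*$ and $0\le N\le L$, the event $\mathcal B(z^0,N)$ is defined by conditions (B1)–(B3) below.

**(B1)** The points $z^{j+1}=\Phi(z^j)$, $0\le j<N$, exist and satisfy $|z^{j+1}_2-z^j_2|\le\kappa s$. All the points $z^0,\dots,z^N$ are at distance at least $10\ell$ from the boundary of $\Lambda^*$.

Put $a=z^0_1-\ell$ and $b=z^N_1+\ell$. Let $\gamma:[a,b]\to\mathbb R$ be the $2\kappa$-Lipschitz function whose graph is the polygon through
$$z^0-\ell(1,\kappa),\quad z^0,\ \dots,\ z^N,\quad z^N+\ell(1,\kappa/2).$$
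The *tube* $R$ is the graph induced by the vertices $x$ with $a\le x_1\le b$ and $|x_2-\gamma(x_1)|\le\ell$. The *gates* $I_a$ and $I_b$ consist of its vertices in the columns $a$ and $b$ with $|x_2-\gamma(x_1)|\le s$. Edges of $\Lambda^*$ not in $R$ are called *exterior*.

**(B2)** There is an open path in $R$ from $I_a$ to $I_b$ along which $|x_2-\gamma(x_1)|\le s$.

**(B3)** Every open path of exterior edges which starts in $R\setminus(I_a\cup I_b)$ has diameter less than $s$.

**Proposition 6.3.** *Suppose that $\Gamma\neq\emptyset$, and that $\eta$ is $\theta$-tight at $(x,r)$ and at $(x,s)$ for every $x\in\Lambda^*$. Then the image of $\eta$ under some symmetry of the square belongs to one of the events $\mathcal B(z^0,N)$.*

*Proof.* The hypotheses are invariant under the symmetries of the square.

**Step 1. Walls do not end at flat points.** *If $x$ is flat along a line of slope $t$, with $|t|\le1/10$, then $x$ is joined inside $Q_s(x)$ to both columns $x_1\pm s/2$.*

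Use tightness at $(x,s)$, and put $x^\pm=x\pm m(1,t)$. Marked points that belong to $\Gamma$ lie within distance $2w$ of $x^+$ or of $x^-$, in the columns $x_1\pm m$. Marked clusters not contained in $\Gamma$ have diameter less than $w$. Let $\chi=1$ if some block of $\pi$ has points of $\Gamma$ near both $x^+$ and $x^-$, and $\chi=0$ otherwise. Then
$$\mathfrak m(\pi)\le\chi\,\tau(x^+-x^-)+Cw .$$
By Lemma 6.1 the cluster of $x$ leaves $Q_s(x)$. So $x$ lies in a marked cluster, say $Z_1$, and $|F_1|\ge cs$. Suppose that $Z_1$ does not have marked points near both $x^+$ and $x^-$. If $\chi=1$, a different marked cluster contributes a length at least $\tau(x^+-x^-)-Cw$. In both cases
$$\sum_i|F_i|\ge\mathfrak m(\pi)+cs-Cw>\mathfrak m(\pi)+\theta s,$$
which contradicts tightness. Since $m\ge s/2$, the claim follows.

**Step 2. The walk.** If $x$ and $y$ are flat and $|x-y|\le\rho/2$, their lines form an angle at most $C\varepsilon$. This is because a segment of length $\rho/2$ of the second line lies within distance $2w$ of the first.

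Call a point *steep* if it is flat along a line whose direction satisfies $|u_2|\ge\kappa|u_1|$. By Lemma 6.1 there is a flat point. After exchanging the coordinates if necessary, there is a steep one. Let $z^0$ be a highest steep point. By Lemma 6.1,
$$\text{every point of $\Gamma$ higher than $z^0_2-\rho$ is flat.}\tag{6.2}$$

Move upwards from $z^0$ along its steep line for a distance $\rho/4$. Within distance $w$ there is a point of $\Gamma$ higher than $z^0$, which is flat and not steep. Hence, after a reflection in the vertical axis if necessary, the slope $t_0$ of that line belongs to $[\kappa,\kappa+C\varepsilon]$.

Suppose that $z^j$ is not lower than $z^0$, and is flat with slope $t_j\in[\kappa/2,3\kappa/2]$. By Step 1, $z^{j+1}=\Phi(z^j)$ exists. It belongs to $\Gamma$, so
$$|z_2^{j+1}-z^j_2-t_js/2|\le2w .$$
Thus $0<z_2^{j+1}-z_2^j\le\kappa s$. It follows that $z^{j+1}$ is flat and not steep, with a slope $t_{j+1}<\kappa$ such that $|t_{j+1}-t_j|\le C\varepsilon$. The box is finite, so there is a first $N\le L$ with $t_N<\kappa/2$. It satisfies $t_N\ge\kappa/2-C\varepsilon$.

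**Step 3. Verification of (B1)–(B3).** The line of $z^j$ has slope in $[2\kappa/5,3\kappa/2]$. Its two points at distance $\rho$ from $z^j$ are within distance $w$ of $\Lambda^*$. So $z^j$ is at distance at least $\kappa\rho/3-w\ge10\ell$ from the boundary. This proves (B1).

Inside $B(z^j,6\ell)$, the graph of $\gamma$ is within distance $Cw$ of the line of $z^j$. Here we use that the $z^i$ belong to $\Gamma$, and that $t_0=\kappa+O(\varepsilon)$ and $t_N=\kappa/2+O(\varepsilon)$. Consequently, every $x\in\Gamma$ with $a\le x_1\le b$ which is within distance $3\ell$ of some $z^j$ satisfies
$$|x_2-\gamma(x_1)|\le Cw\le s.\tag{6.3}$$

A vertex of $R\setminus(I_a\cup I_b)$ which touches an exterior edge violates (6.3). So it is not in $\Gamma$, and its cluster has diameter less than $w\le s$. This proves (B3).

Finally, concatenate the open paths from $z^j$ to $z^{j+1}$. Using Step 1 and (6.2) repeatedly, prolong the result to the left of $z^0$ and to the right of $z^N$, until it reaches the columns $a$ and $b$. A subpath crosses from column $a$ to column $b$, and it satisfies (6.3). This proves (B2). $\square$

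## 7. Moving the Wall

We now translate the bent wall downwards inside its tube. The tube depends on the configuration, and there are exponentially many possible tubes. What makes the estimate work is that the tube can be read off from every intermediate configuration.

By strict convexity,
$$g:=\tau(1,\kappa)+\tau(1,\kappa/2)-2\tau(1,3\kappa/4)>0 .$$

**Proposition 7.1.** *With the choices (6.1), for all $z^0$, $N$ and $f$,*
$$\mathbf E\big[f^2;\mathcal B(z^0,N)\big]\le L^Ke^{K\ell}\mathcal E(f)+e^{-g\ell/2}\mu(f^2).$$

Fix $z^0$ and $N$, and write $\mathcal B=\mathcal B(z^0,N)$. The columns $a$ and $b$ are then deterministic. Put $v=(0,-\lfloor\kappa\ell/4\rfloor)$.

For $\eta\in\mathcal B$, the *core* $T$ is the graph induced by the vertices with
$$z^0_1-s\le x_1\le z_1^N+s,\qquad|x_2-\gamma(x_1)|\le2s .$$
It contains all the squares $Q_s(z^j)$. Both $T$ and $T+v$ lie in $R$, at distance at least $\ell/2$ from the exterior edges.

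The *type* of $\eta$ consists of the points $z^j$, the restriction of $\eta$ to $T$, and its restriction to the exterior edges. For a given type, define the following events.

- $O$: the exterior edges have the prescribed states.
- $P$: the edges of $T$ have the prescribed states. Let $P'$ be the translate of $P$ by $v$.
- $J$: condition (B2) holds.
- $J'$: all edges inside the two gates are open, and the gates are joined by an open path in $R$.

The configurations of this type form the event $O\cap P\cap J$. Put $\nu=\psi_L(\cdot\,|\,O)$. By (P1), $\nu$ is also $\psi$ conditioned on $O$ and on the edges leaving $\Lambda^*$ being closed. Since $A$ is large, (P3) applies to all sets below which are at distance at least $s/2$.

**Lemma 7.2.** *For every type,*
$$\nu(P\cap J)\le\psi(P)\,e^{-\ell\tau(1,\kappa)-\ell\tau(1,\kappa/2)+Ks},\qquad \nu(P'\cap J')\ge\psi(P)\,e^{-2\ell\tau(1,3\kappa/4)-Ks}.$$

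*Proof.* On $J$, an open path crosses from left to right each of the two parts of the band $\{|x_2-\gamma(x_1)|\le s\}$ given by
$$a+s\le x_1\le z_1^0-2s,\qquad z^N_1+2s\le x_1\le b-s .$$
By (P4), these crossings have $\psi$-probabilities at most $e^{-\ell\tau(1,\kappa)+Cs}$ and $e^{-\ell\tau(1,\kappa/2)+Cs}$. The two parts, the core and the exterior edges are at mutual distance at least $s/2$. So (P3) gives the first bound.

For the second bound, consider the segment from $(a+s,\gamma(a))$ to $z^0+v-(2s,0)$, and the segment from $z^N+v+(2s,0)$ to $(b-s,\gamma(b))$. Round their endpoints to vertices. Both have displacement $\ell(1,3\kappa/4)+O(s)$. By Lemma A.1, the endpoints of each are connected within distance $\sqrt\ell$ of the segment with $\psi$-probability at least $e^{-\ell\tau(1,3\kappa/4)-Cs}$. These two events, $P'$ and the exterior are supported at mutual distance at least $s/2$, so (P3) applies. Also $\psi(P')=\psi(P)$.

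By (B2), the event $P'$ provides an open crossing of $T+v$ from left to right. To obtain $J'$, it remains to open the gates and to join the three open paths to each other and to the gates. This requires at most $Cs$ edges of $R$, none of them in $T+v$. Finite energy completes the proof. $\square$

Sample $\eta$ from $\psi_L$. On $\mathcal B$, sample $\eta'$ from $\nu(\cdot\,|\,P'\cap J')$, where the events are those of the type of $\eta$. Denote the joint law by $\mathbb Q$.

For a column $j$ with $a\le j\le b+1$, let $R_<$ be the set of edges of $R$ whose midpoint is strictly to the left of $j$. Let $R_>$ be the set of the other edges of $R$. Define $\eta^j$ to be equal to $\eta'$ on $R_<$ and to $\eta$ elsewhere. Thus $\eta^a=\eta$ and $\eta^{b+1}=\eta'$.

**Lemma 7.3.** *For every configuration $\zeta$ and every $j$,*
$$\mathbb Q(\mathcal B,\ \eta'=\zeta)\le e^{-g\ell+Ks}\psi_L(\zeta),\qquad\mathbb Q(\mathcal B,\ \eta^j=\zeta)\le e^{K\ell}\psi_L(\zeta).$$

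*Proof.* We first check that $j$ and $\zeta=\eta^j$ determine the type of $\eta$. For an edge $e$ of $T$, we have $\eta(e)=\zeta(e+v)$ if the midpoint of $e$ is to the left of $j$, and $\eta(e)=\zeta(e)$ otherwise. So, once $z^i$ is known, we can read $\eta$ on $Q_s(z^i)$ and find $z^{i+1}$. Starting from $z^0$ we recover $\gamma$, $T$ and $R$. We then recover the restrictions of $\eta$ to $T$ and to the exterior edges.

Hence only one type contributes to each of the two probabilities. For $\eta'=\eta^{b+1}$, if the probability is not zero, then
$$\mathbb Q(\mathcal B,\ \eta'=\zeta)=\psi_L(\zeta)\,\frac{\nu(P\cap J)}{\nu(P'\cap J')}.$$
The first bound now follows from Lemma 7.2.

The measure $\nu$ is the random-cluster measure on $R$, with vertices identified when they are joined by open exterior edges. After these identifications, the graphs $R_<$ and $R_>$ share at most $C\ell$ vertices. Indeed, by (B3), a shared class contains a vertex of column $j$, or a vertex of a gate, or a boundary vertex of $R$ within distance $s$ of column $j$. So, by (P1), any two events $A_<$ and $A_>$ depending on $R_<$ and $R_>$ satisfy
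$$e^{-C\ell}\nu(A_<)\nu(A_>)\le\nu(A_<\cap A_>)\le e^{C\ell}\nu(A_<)\nu(A_>).\tag{7.1}$$

Split the cylinder events $P$, $P'$ and $\{\zeta\}$ into their parts on $R_<$ and on $R_>$. Since $v$ is vertical, $P'_>$ is the translate of $P_>$. By (7.1) and Lemma 7.2,
$$\mathbb Q(\mathcal B,\ \eta^j=\zeta)\le\psi_L(O)\,\frac{\nu(P_<\cap\zeta_>)\,\nu(\zeta_<\cap P'_>)}{\nu(P'\cap J')}\le e^{C\ell}\,\psi_L(\zeta)\,\frac{\nu(P_<)\,\nu(P'_>)}{\psi(P)} .$$
By (P3) and translation invariance, $\nu(P'_>)\le2\psi(P_>)\le4\nu(P_>)$. By (7.1) and (P3),
$$\nu(P_<)\,\nu(P_>)\le e^{C\ell}\nu(P)\le2e^{C\ell}\psi(P).$$
This proves the second bound. $\square$

*Proof of Proposition 7.1.* Let $\eta\in\mathcal B$. We join $\eta$ to $\eta'$ by changing one edge at a time, in such a way that the wall is never broken.

Let $\bar\eta^{a-1}$ be $\eta$ with the at most $4s$ edges inside the gates opened. By Lemma 4.2 i),
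$$h(\eta)\le q^{2s}\,h(\bar\eta^{a-1}).\tag{7.2}$$
For $a\le j\le b$, let $\bar\eta^j$ be $\eta^j$ with the gates and all the vertical edges of $R$ in column $j$ opened. Put $\bar\eta^{b+1}=\eta'$. All these configurations belong to $J'$. For $a\le j\le b$, this is because $\eta'$ joins $I_a$ to column $j$, while $\eta$ joins column $j$ to $I_b$.

To pass from $\bar\eta^j$ to $\bar\eta^{j+1}$, first open, one at a time, the edges that have to be opened. Then close, one at a time, those that have to be closed. Only edges of $R$ touching the columns $j$ and $j+1$ are involved. Every intermediate configuration dominates $\bar\eta^j$ or $\bar\eta^{j+1}$, so it belongs to $J'$. Let
$$\zeta_0=\bar\eta^{a-1},\ \zeta_1,\ \dots,\ \zeta_k=\eta'$$
be the resulting sequence. Its length satisfies $k\le CL\ell$.

We claim that Lemma 4.2 ii) applies to every step, with thinness $3\ell$. Let $\zeta^-\le\zeta^+$ be two consecutive configurations, differing at $e$. Suppose that the endpoints of $e$ are joined by an open path in $\zeta^-$, and consider the excursions of this path along exterior edges.

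- An excursion with an endpoint outside the gates has diameter less than $s$, by (B3).
- An excursion with both endpoints in the gates can be replaced by an open path in $R$, because $\zeta^-\in J'$.

So $e$ lies on an open circuit of $\zeta^+$ which stays within distance $s$ of $R$. The sites enclosed by this circuit form a $3\ell$-thin set, and the claim is proved.

By the claim, (7.2) and the Cauchy–Schwarz inequality,
$$h(\eta)^2\le2q^{4s}\Big(h(\eta')^2+2k\sum_{i=0}^kW_{3\ell}(\zeta_i)\Big).\tag{7.3}$$

Each $\zeta_i$ is obtained from some $\eta^j$ by changing edges of the gates and edges of $R$ touching two adjacent columns. The changed edges lie in a set of at most $C\ell$ edges, which is specified by $j$ and by the heights of the tube there and at the gates. So there are at most $L^Ce^{C\ell}$ possible sets of changed edges. By finite energy and the second bound of Lemma 7.3,
$$\mathbb Q\Big[\sum_iW_{3\ell}(\zeta_i);\ \mathcal B\Big]\le L^Ce^{C\ell}\,\psi_L(W_{3\ell}).$$
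Integrate (7.3) over $\mathcal B$. Lemma 4.1 and the first bound of Lemma 7.3 give
$$\mathbf E[f^2;\mathcal B]\le e^{-g\ell+Cs}\mu(f^2)+L^Ce^{C\ell}\mathcal E(f).$$
Choosing $\varepsilon_1$ so small that $Cs\le g\ell/2$ completes the proof. $\square$

*Proof of Proposition 3.2.* By Proposition 6.3, the event $\{\Gamma_w\ne\emptyset\}$ is covered by at most $CL^3$ events of two kinds:

- failure of tightness at some $(x,r)$ or $(x,s)$;
- images of the events $\mathcal B(z^0,N)$ under the symmetries of the square.

The measure $\mathbf P$ and the form $\mathcal E$ are invariant under these symmetries. The lengths $s$ and $\ell$ are at least fixed multiples of $r$. So Propositions 5.2 and 7.1 give
$$\mathbf E[f^2;\Gamma_w\neq\emptyset]\le L^{C'}e^{C'r}\mathcal E(f)+CL^3e^{-c'r}\mu(f^2),$$
where $C',c'>0$ depend on $\varepsilon_1$ and $\theta$ but not on $A$. Since $r=\lceil A\log L\rceil$, it suffices to take $A$ large, with $c'A\ge\alpha+4$. $\square$

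## A. Appendix

We prove here two standard estimates used above.

**Lemma A.1.** *As $n\to\infty$, the following bounds hold uniformly over vertices $y,z$ with $|y-z|\le4n$.*

*i) With $\psi$-probability at least $e^{-\tau(z-y)-o(n)}$, the vertices $y$ and $z$ are joined by an open path within distance $\sqrt n$ of the segment $[y,z]$.*

*ii) If $y$ and $z$ lie in a rectangle $Q$ with sides between $n/2$ and $2n$, then $\psi_Q(y\leftrightarrow z)\ge e^{-\tau(z-y)-o(n)}$.*

*Proof.* If $|y-z|\le n^{1/4}$, use finite energy. Otherwise cut $[y,z]$ into steps of length between $n^{1/4}$ and $2n^{1/4}$, and round their endpoints to vertices. By (P4), the endpoints of a step $x$ are connected with probability $e^{-\tau(x)-o(n^{1/4})}$. By (P2), their cluster has diameter larger than $\sqrt n/2$ with probability at most $Ce^{-c\sqrt n}$, which is negligible in comparison. The FKG inequality gives i).

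For ii), join $y$ and $z$ by open lattice paths of length $O(\sqrt n)$ to two vertices at distance at least $2\sqrt n$ from the boundary of $Q$. This costs a factor $e^{-C\sqrt n}$. Apply i) to the new vertices, and pass from $\psi$ to $\psi_Q$ by (P1) and (P3). $\square$

**Lemma A.2.** *Let $\Delta\subset\Lambda$ be a rectangle of sites with sides at most $2n$. Let $\mathrm{Var}_\Delta$ be the variance given the colors outside $\Delta$. Then $\mu(\mathrm{Var}_\Delta f)\le e^{Kn}\mathcal E(f)$.*

*Proof.* Fix the colors outside $\Delta$, and let $\sigma,\sigma'$ be independent samples of the conditional measure $\mu_\Delta$. Transform $\sigma$ into $\sigma'$ one site at a time, column by column. At a given step, let $\xi$ be the current configuration. Let $\bar\xi$ be the complementary one, equal to $\sigma$ on the treated sites and to $\sigma'$ on the others.

The pair $(\xi,\bar\xi)$ determines $(\sigma,\sigma')$. At most $2n+1$ neighboring pairs join a treated site to an untreated site of $\Delta$. Therefore
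$$\mu_\Delta(\sigma)\mu_\Delta(\sigma')\le e^{Cn}\mu_\Delta(\xi)\mu_\Delta(\bar\xi).$$
Apply the Cauchy–Schwarz inequality along the path and sum over $\bar\xi$. This bounds $\mathrm{Var}_\Delta f$ by
$$4n^2e^{Cn}\sum_{x\in\Delta}\sum_i\mu_\Delta\big[(f(\xi)-f(\xi^{x,i}))^2\big].$$
Averaging over the outside colors gives the claim (see also [10]). $\square$

## B. References

[1] K. S. Alexander: On weak mixing in lattice models. *Probab. Theory Related Fields* **110** (1998), 441–471.

[2] D. Bakry, F. Barthe, P. Cattiaux and A. Guillin: A simple proof of the Poincaré inequality for a large class of probability measures. *Electron. Commun. Probab.* **13** (2008), 60–66.

[3] V. Beffara and H. Duminil-Copin: The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. *Probab. Theory Related Fields* **153** (2012), 511–542.

[4] A. Blanca and A. Sinclair: Random-cluster dynamics in $\mathbb Z^2$. *Probab. Theory Related Fields* **168** (2017), 821–847.

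[5] M. Campanino, D. Ioffe and Y. Velenik: Fluctuation theory of connectivities for subcritical random cluster models. *Ann. Probab.* **36** (2008), 1287–1321.

[6] L. Coquille, H. Duminil-Copin, D. Ioffe and Y. Velenik: On the Gibbs states of the noncritical Potts model on $\mathbb Z^2$. *Probab. Theory Related Fields* **158** (2014), 477–512.

[7] H. Duminil-Copin, A. Raoufi and V. Tassion: Sharp phase transition for the random-cluster and Potts models via decision trees. *Ann. of Math.* **189** (2019), 75–99.

[8] S. Ganguly and R. Gheissari: Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180 (2026).

[9] R. Gheissari and E. Lubetzky: Mixing times of critical two-dimensional Potts models. *Comm. Pure Appl. Math.* **71** (2018), 994–1046.

[10] R. Gheissari and E. Lubetzky: The effect of boundary conditions on mixing of 2D Potts models at discontinuous phase transitions. *Electron. J. Probab.* **23** (2018), paper 57.

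[11] G. Grimmett: *The Random-Cluster Model*. Grundlehren der mathematischen Wissenschaften **333** (2006). Springer.

[12] T. Hutchcroft: New critical exponent inequalities for percolation and the random cluster model. *Probab. Math. Phys.* **1** (2020), 147–165.

[13] M. Jerrum and A. Sinclair: Approximating the permanent. *SIAM J. Comput.* **18** (1989), 1149–1178.

[14] I. M. Lifshitz: Kinetics of ordering during second-order phase transitions. *Sov. Phys. JETP* **15** (1962), 939–942.

[15] E. Lubetzky, F. Martinelli, A. Sly and F. L. Toninelli: Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality. *J. Eur. Math. Soc.* **15** (2013), 339–386.

[16] F. Martinelli: On the two-dimensional dynamical Ising model in the phase coexistence region. *J. Statist. Phys.* **76** (1994), 1179–1246.

[17] F. Martinelli and F. L. Toninelli: On the mixing time of the 2D stochastic Ising model with "plus" boundary conditions at low temperature. *Comm. Math. Phys.* **296** (2010), 175–213.

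[18] G. Posta: Equilibrium fluctuations for a one-dimensional interface in the solid on solid approximation. *Electron. J. Probab.* **10** (2005), 962–987.

[19] M. Ullrich: Swendsen–Wang is faster than single-bond dynamics. *SIAM J. Discrete Math.* **28** (2014), 37–48.
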